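\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\def\R{\mathbb R}
\def\E{\mathbb E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Ratios of the Riemann zeta function on the microscopic scale: gaps between zeros down to half the mean spacing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove, under the Riemann hypothesis, that for every $c>1/2$ a positive proportion of the gaps between consecutive zeros of the zeta function are smaller than $c$ times the mean spacing. With zeros counted according to multiplicity, we also prove unconditionally that for $0<\kappa<1$, the interval $[T,T+T^\kappa]$ contains two consecutive ordinates which are at most $1/(1+\kappa)+o(1)$ mean spacings apart. In particular the lower limit of the normalized gaps is at most $1/2$, which is the barrier set by the Alternative Hypothesis. The proof uses ratios of values of $\zeta$ at distance of order $1/\log T$. In the absence of small gaps, one such ratio takes its values in a half-plane. We show that its average against the squared modulus of a second, truncated, ratio lies outside this half-plane. For points on the unit circle, the same argument gives an exact and optimal bound.
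\end{abstract}

\tableofcontents

\section{Introduction}

Since Montgomery's work on pair correlation \cite{Mon73}, the zeros of the Riemann zeta function have been expected to behave locally like the eigenvalues of a large random unitary matrix. Gaps between consecutive zeros should therefore be arbitrarily small compared with the mean spacing. In the search for such gaps, one half of the mean spacing is a natural target. Conrey and Iwaniec \cite{CI02} showed that sufficiently many gaps slightly below this value would give strong effective lower bounds for class numbers. On the other hand, the known correlations of the zeros \cite{Mon73,RS96} are compatible with the Alternative Hypothesis, under which the normalized gaps are close to positive multiples of $1/2$ (Lagarias and Rodgers \cite{LR20}, Tao \cite{Tao19}). Existing methods stop short of $1/2$, and it has been an open problem to reach it. We do so in this paper.

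Our starting point is an idea of Chhaibi, Najnudel and Nikeghbali \cite{CNN17}. They divide the characteristic polynomial of a Haar unitary matrix by its value at a microscopically close point. The large non-local factor cancels, and what remains is a product over the zeros. Away from the unit circle, such ratios have bounded moments and explicit averages. We apply this idea to $\zeta$ twice: one ratio detects small gaps, and another one serves as a weight. We use neither the conjectures of \cite{CNN17} nor any other random matrix conjecture. The results are as follows.

\begin{enumerate}
\item \textbf{A positive proportion of small gaps:} under the Riemann hypothesis, any constant larger than $1/2$ is admissible. The best constant known to us for this statement was $0.6039$.
\item \textbf{Small gaps in short intervals:} we obtain an unconditional bound in every interval $[T,T+T^\kappa]$. It implies that the lower limit of the normalized gaps is at most $1/2$. The best bound known to us was $0.50895$.
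\item \textbf{The unitary model:} we find exactly how well separated $N$ random points of the circle can be, if they share certain low-degree moments with the Circular Unitary Ensemble.
\end{enumerate}

\subsection{Small gaps between the zeros of the zeta function}

Let $0<\gamma_1\leq\gamma_2\leq\cdots$ be the positive ordinates of the non-trivial zeros, repeated according to multiplicity. Their mean spacing at height $T$ is asymptotic to $2\pi/\log T$, and one sets
$$\mu=\liminf_{j\to\infty}\,(\gamma_{j+1}-\gamma_j)\frac{\log\gamma_j}{2\pi}.$$
The bounds recalled below were all proved under the Riemann hypothesis.

Montgomery \cite{Mon73} obtained $\mu\leq0.68$. Montgomery and Odlyzko \cite{MO84} reached $0.5179$ by averaging the number of zeros in a short interval against the squared modulus of a Dirichlet polynomial. Better choices of this polynomial gave $0.5172$ \cite{CGG84}, $0.5155$ \cite{BMN10}, $0.5154$ \cite{FW12} and $0.515396$ \cite{Pre16}. Goldston, Trudgian and Turnage-Butterbaugh \cite{GTT23} proved that this method cannot go below $0.5042$. Recently, Inoue \cite{Ino26} combined it with pair correlation ideas and obtained $0.50895$.

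These arguments do not produce a positive proportion of small gaps. For that question, the constant $0.77$ was obtained in \cite{CGGGH85} and $0.6878$ in \cite{Sou96}. Pair correlation methods then led to $0.606894$ \cite{CCLM17} and to $0.6039$ \cite{CGL20,BGMM23}. Our main result improves both series of bounds.

\begin{thm}\label{thm:main}
Assume the Riemann hypothesis, and let $c>1/2$. There exists $\delta>0$ such that for all sufficiently large $T$, at least $\delta\,T\log T$ indices $j$ satisfy
$$T\leq\gamma_j\leq\gamma_{j+1}\leq2T,\qquad \gamma_{j+1}-\gamma_j<\frac{2\pi c}{\log T}.$$
\end{thm}

If one small gap is enough, no hypothesis is needed and the interval can be much shorter.

\begin{thm}\label{thm:local}
Let $0<\kappa<1$ and $c>1/(1+\kappa)$. For all sufficiently large $T$, there exists $j$ such that
$$T\leq\gamma_j\leq\gamma_{j+1}\leq T+T^\kappa,\qquad \gamma_{j+1}-\gamma_j<\frac{2\pi c}{\log T}.$$
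\end{thm}

Letting $\kappa$ tend to $1$, we get the following.

\begin{corollary}
One has $\mu\leq1/2$.
\end{corollary}

\begin{rmk}
As usual in this problem, a multiple zero gives a gap equal to zero. So does a pair $\rho$, $1-\bar\rho$ of zeros off the critical line, and this is why Theorem \ref{thm:local} is unconditional. We do not prove the strict inequality $\mu<1/2$, and our results have no consequence for class numbers.
\end{rmk}

\subsection{Ratios and the half-plane property}

Let $b=2\pi c/\log T$, and suppose that all gaps near height $T$ are at least $b$. The intervals $[\gamma_j-b,\gamma_j)$ are then disjoint. To the right of the critical line, the argument of
$$\Phi(s)=\frac{\zeta(s+ib)}{\zeta(s)}$$
is, up to a known constant, $\pi$ times the Poisson integral of the indicator function of their union. Hence $\Phi$ takes its values in a half-plane, and so does any average of $\Phi$ against a weight $|R|^2$. We take for $R$ a truncation of the Dirichlet series of $\zeta(s+a+ib)/\zeta(s+ib)$, where $a$ is a large multiple of $1/\log T$. The product of the two ratios telescopes, which makes the average easy to compute. If the truncation is at $T^\theta$, the average leaves the half-plane when $c$ exceeds $1/(1+\theta)$.

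The use of a weight $|R|^2$ comes from \cite{MO84}. The method of that paper amounts to averaging the argument of $\Phi$, whereas we average $\Phi$ itself. Exponentiating a Cauchy integral of a bounded density in order to get a function with values in a half-plane is a classical device in the Markov moment problem \cite{AK62}. Signs of quotients of $L$-functions, forced by an assumption on the spacing of zeros, also appear in Zhang's preprint \cite{Zha22}. Averages of ratios of $\zeta$ at this scale go back to Farmer \cite{Far93}. The bound on their moments which we need for Theorem \ref{thm:main} is due to Rodgers \cite{Rod17}.

The argument has an exact finite counterpart. For $\lambda_1,\dots,\lambda_N$ on the unit circle, we write
\begin{equation}\label{eq:hk}
Z(z)=\prod_{j=1}^N(1-\bar\lambda_jz),\qquad \frac1{Z(z)}=\sum_{k\geq0}h_kz^k.
\end{equation}
For the eigenvalues of a Haar unitary matrix, $h_k$ is an irreducible character, so that $\E|h_k|^2=1$.

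\begin{thm}\label{thm:unitary}
Let $N\geq2$ and $n\geq1$. Suppose that $N$ random points of the unit circle satisfy $\E|h_k|^2=1$ for $0\leq k\leq n$. Then, for every $\varphi>2\pi/(N+n)$, two of them are at angular distance less than $\varphi$ with positive probability. The constant $2\pi/(N+n)$ is optimal for all $N$ and $n$.
\end{thm}

The case $n=N$ corresponds to what is known for $\zeta$, and gives half the mean spacing. It answers a finite-dimensional version of a question of Lagarias and Rodgers \cite{LR21}, who asked how large the minimal gap of a point process can be if its band-limited correlations are those of the sine process.

\subsection{Outline of the paper}

Theorem \ref{thm:local} is proved in Section \ref{sec:local}. We study the argument of $\Phi$ in Section \ref{sec:arg}, the coefficients of the ratios in Section \ref{sec:coef}, and the weighted average in Section \ref{sec:mean}. In Section \ref{sec:moments}, we bound the moments of the weight and deduce Theorem \ref{thm:main}. Section \ref{sec:unitary}, which can be read independently, contains the proof of Theorem \ref{thm:unitary}.

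\section{Proof of Theorem \ref{thm:local}}\label{sec:local}

Both theorems on $\zeta$ become weaker when $c$ increases. We can therefore fix $\kappa$ and $c$ with
$$0<\kappa<1,\qquad \frac1{1+\kappa}<c<1.$$
We use further positive constants $\theta,\eta,A,\varepsilon,\kappa'$, such that $\theta+\varepsilon<\kappa'<\kappa$. They will be chosen in Proposition \ref{prop:negative}. We set
$$\ell=\log T,\quad B=2\pi c,\quad \sigma=\frac12+\frac\eta\ell,\quad a=\frac A\ell,\quad b=\frac B\ell,\quad H=T^{\kappa'}.$$
Throughout, $T$ is large. Unless otherwise stated, implied constants and the letter $C$ may depend on all the fixed parameters.

For $U\in[T,2T]$, let $I_U=[U-2H\ell,U+2H\ell]$. We call $U$ \emph{admissible} if all the zeros with ordinate in $I_U$ lie on the critical line. All estimates are uniform in admissible $U$.

\subsection{On the size and the argument of the ratio}\label{sec:arg}

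\begin{lemma}\label{lem:size}
Let $T/2\leq t\leq3T$, and suppose that the zeros whose ordinate is within distance $2$ of $t$ lie on the critical line. For $w\in\{a,ib\}$, $\Im s=t$ and $\Re s\geq\sigma$,
$$\left|\frac{\zeta(s+w)}{\zeta(s)}\right|\leq T^C.$$
If in addition consecutive ordinates in $[t-2,t+2]$ differ by at least $b$, the bound can be replaced by $\ell^C$.
\end{lemma}

\begin{proof}
We integrate $\zeta'/\zeta$ along the segment $[s,s+w]$, whose length is $O(1/\ell)$. The integrand is bounded where the real part exceeds $2$. At any other point $s'$ of the segment,
$$\frac{\zeta'}{\zeta}(s')=\sum_{|\Im\rho-\Im s'|\leq1}\frac1{s'-\rho}+O(\ell),$$
and the sum has $O(\ell)$ terms \cite[Theorems 9.2 and 9.6(A)]{Tit86}. Each term has modulus at most $\ell/\eta$, so the sum is $O(\ell^2)$. If the ordinates are $b$-separated, it is
$$O\Big(\ell+\sum_{1\leq k\leq C\ell}\frac1{kb}\Big)=O(\ell\log\ell).$$
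Both bounds follow by exponentiating.
\end{proof}

Let $P$ be the Poisson kernel at height $y=\eta/\ell$, that is, $\pi P(x)=y/(y^2+x^2)$. For a bounded interval $I\subset(0,\infty)$, we define
$$n_I(x)=\#\{j:\ \gamma_j\in I,\ x<\gamma_j\leq x+b\}.$$
We also write $\omega_U=(U/2\pi)^{ib/2}$, and note that $\omega_U=e^{i\pi c}+O(1/\ell)$.

\begin{proposition}\label{prop:arg}
If $U$ is admissible and $|t-U|\leq H\ell$, then $\omega_U\Phi(\sigma+it)$ has an argument equal to
$$\pi\,(P*n_{I_U})(t)+O(\Delta),\qquad\text{where }\Delta=\frac HT+\frac1H.$$
\end{proposition}

\begin{proof}
One determination of the argument of $\Phi(\sigma+it)$ is
$$\int_0^b\Re\frac{\zeta'}{\zeta}(\sigma+it+ix)\,dx.$$
The Hadamard product and Stirling's formula give (see \cite[Chapter 12]{Dav00})
$$\Re\frac{\zeta'}{\zeta}(\sigma+it)=\sum_\rho\Re\frac1{\sigma+it-\rho}-\frac12\log\frac t{2\pi}+O(1/t).$$
After integration, the last two terms contribute $-\frac b2\log(U/2\pi)+O(H/T)$, and the main part of this is cancelled by $\omega_U$.

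A zero with ordinate $\gamma\in I_U$ is on the critical line, so it contributes
$$\pi\int_0^bP(t+x-\gamma)\,dx=\pi\int_{\gamma-b}^{\gamma}P(t-x)\,dx.$$
These terms add up to $\pi(P*n_{I_U})(t)$. Any other zero satisfies $|\gamma-t|\geq H\ell$ and contributes $O(b/|\gamma-t|^2)$. There are $O(\log(2+|x|))$ ordinates in $[x,x+1]$, so the total contribution of these zeros is $O(1/H)$.
\end{proof}

Let $D(I)$ be the number of indices $j$ such that $\gamma_j,\gamma_{j+1}\in I$ and $\gamma_{j+1}-\gamma_j<b$. The next statement bounds the failure of the half-plane property in terms of $D(I)$.

\begin{corollary}\label{cor:sign}
Let $E_I=P*(n_I-1)_+$. Then
\begin{equation}\label{eq:excess}
\int_\R E_I(t)\,dt\leq b\,D(I).
\end{equation}
If $U$ is admissible, $I_U\subset I$ and $|t-U|\leq H\ell$, then
\begin{equation}\label{eq:sign}
-\Im\big(\omega_U\Phi(\sigma+it)\big)\leq|\Phi(\sigma+it)|\,\big(\min(1,\pi E_I(t))+C\Delta\big).
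\end{equation}
\end{corollary}

\begin{proof}
The integral of $(n_I-1)_+$ is the sum of the lengths of the intervals $[\gamma_j-b,\gamma_j)$, $\gamma_j\in I$, minus the measure of their union. This difference equals
$$\sum_{\gamma_j,\gamma_{j+1}\in I}\big(b-(\gamma_{j+1}-\gamma_j)\big)_+\leq b\,D(I).$$
Since $P$ has integral $1$, we get \eqref{eq:excess}.

Next, $0\leq n_{I_U}\leq1+(n_I-1)_+$. Hence $\psi=\pi(P*n_{I_U})(t)$ lies in $[0,\pi+\pi E_I(t)]$, and therefore $-\sin\psi\leq\min(1,\pi E_I(t))$. Proposition \ref{prop:arg} now gives \eqref{eq:sign}.
\end{proof}

\subsection{Estimates for the coefficients of the ratios}\label{sec:coef}

For $\Re w\geq0$ and $\Re s>1$, we write
$$\frac{\zeta(s+w)}{\zeta(s)}=\sum_{n\geq1}\frac{d_w(n)}{n^s}.$$
The function $d_w$ is multiplicative, and for $k\geq1$,
$$d_w(p^k)=p^{-(k-1)w}(p^{-w}-1).$$
In this subsection, $*$ denotes Dirichlet convolution. The telescoping identity
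$$\frac{\zeta(s+ib)}{\zeta(s)}\cdot\frac{\zeta(s+a+ib)}{\zeta(s+ib)}=\frac{\zeta(s+a+ib)}{\zeta(s)}$$
can be written as
\begin{equation}\label{eq:telescope}
\sum_{km=n}d_{ib}(k)\,d_a(m)\,m^{-ib}=d_{a+ib}(n).
\end{equation}

Fix a smooth function $V:\R\to[0,1]$, equal to $1$ on $[0,\theta]$ and supported in $[-1,\theta+\varepsilon]$. We define
\begin{equation}\label{eq:R}
r_n=d_a(n)\,n^{-ib}\,V\Big(\frac{\log n}{\ell}\Big),\qquad R(s)=\sum_{n\geq1}\frac{r_n}{n^s},\qquad q=d_{ib}*r.
\end{equation}
Thus $R$ is a Dirichlet polynomial of length at most $T^{\theta+\varepsilon}$, and the $q_n$ are the coefficients of $\Phi R$. We need to evaluate
$$M_T=\sum_{n\geq1}\frac{q_n\bar r_n}{n^{2\sigma}}.$$
The multiplicative function $f=(|d_{ib}|*|d_a|)\,|d_a|$ is an upper bound for each of $|q_nr_n|$, $|r_n|^2$ and $|d_{a+ib}(n)d_a(n)|$.

\begin{lemma}\label{lem:majorant}
For every fixed $v>0$, one has $\sum_nf(n)n^{-1-v/\ell}\ll_v1$. Moreover,
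$$\limsup_{T\to\infty}\sum_{T^\theta<n\leq T^{\theta+\varepsilon}}\frac{f(n)}n\leq C_0\,\frac\varepsilon\theta,$$
where $C_0$ depends only on $A$ and $c$.
\end{lemma}

\begin{proof}
Let $m_p=\min\big(2,(A+B)(\log p)/\ell\big)$. For $w\in\{a,ib,a+ib\}$ and $k\geq1$, we have $|d_w(p^k)|\leq m_p$. Hence
$$f(p^k)\leq\big(2m_p+(k-1)m_p^2\big)m_p\leq2k\,m_p^2\leq8k.$$
It follows that
$$\sum_n\frac{f(n)}{n^{1+v/\ell}}\leq\exp\Big(8\sum_p\frac{m_p^2}{p^{1+v/\ell}}\Big).$$
The last sum is bounded, because $\sum_{p\leq T}(\log p)^2/p\ll\ell^2$ and $\sum_{p>T}p^{-1-v/\ell}\ll_v1$. This proves the first claim. Taking $v=1$, we see that $\sum_{n\leq T}f(n)/n$ is bounded in terms of $A$ and $c$.

We now use the following classical estimate \cite[Theorem III.3.5]{Ten15}. If $f\geq0$ is multiplicative and satisfies
$$\sum_{p\leq x}f(p)\log p\leq K_1x\quad(x\geq2),\qquad \sum_p\sum_{k\geq2}\frac{f(p^k)\log p^k}{p^k}\leq K_2,$$
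then for $x\geq2$,
$$\sum_{n\leq x}f(n)\leq(K_1+K_2+1)\,\frac x{\log x}\sum_{n\leq x}\frac{f(n)}n.$$
Here $K_1$ and $K_2$ can be taken absolute, since $f(p^k)\leq8k$. Thus $\sum_{n\leq x}f(n)\leq C_0x/\log x$ for $2\leq x\leq T$. By partial summation, the sum in the second claim is at most $C_0\log(1+\varepsilon/\theta)+C_0/(\theta\ell)$.
\end{proof}

\begin{proposition}\label{prop:diagonal}
Let
\begin{equation}\label{eq:J}
J=1+\frac{A(A+iB)}{2A+iB}\int_0^\theta\big(1-e^{-(2A+iB)\alpha}\big)\,e^{(iB-2\eta)\alpha}\,d\alpha.
\end{equation}
Then $\limsup_{T\to\infty}|M_T-J|\leq C_1\varepsilon$, where $C_1$ depends only on $A$, $c$ and $\theta$.
\end{proposition}

\begin{proof}
Consider the following complex measure on $[0,\infty)$:
$$\nu_T=\sum_{n\geq1}\frac{d_{a+ib}(n)\,d_a(n)}n\,\delta_{(\log n)/\ell}.$$
We first find its limit. Fix $v>0$, and put $w=a+ib$ and $s=1+v/\ell$. The Laplace transform of $\nu_T$ is an Euler product:
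$$\int e^{-v\alpha}\,d\nu_T(\alpha)=\prod_p\Big(1+\frac{(p^{-w}-1)(p^{-a}-1)\,p^{-s}}{1-p^{-s-w-a}}\Big).$$
Since $\sum_pm_p^2/p^2\ll\ell^{-2}$, this product is equal to
\begin{equation}\label{eq:primesum}
\exp\Big(\sum_p(p^{-w}-1)(p^{-a}-1)\,p^{-s}+O(\ell^{-2})\Big).
\end{equation}
On the other hand,
$$\frac{\zeta(s)\,\zeta(s+w+a)}{\zeta(s+w)\,\zeta(s+a)}=\exp\Big(\sum_p\sum_{k\geq1}\frac{(p^{-kw}-1)(p^{-ka}-1)}{k\,p^{ks}}\Big).$$
The terms with $k\geq2$ add up to $O(\ell^{-2})$, so this quotient is also of the form \eqref{eq:primesum}. From the simple pole of $\zeta$ at $1$, we deduce
\begin{equation}\label{eq:laplace}
\int e^{-v\alpha}\,d\nu_T(\alpha)\longrightarrow\frac{(v+A+iB)(v+A)}{v\,(v+2A+iB)}=1+\frac{A(A+iB)}{v\,(v+2A+iB)}.
\end{equation}
The right-hand side is the Laplace transform of
$$\nu=\delta_0+\frac{A(A+iB)}{2A+iB}\big(1-e^{-(2A+iB)\alpha}\big)\,d\alpha.$$
By Lemma \ref{lem:majorant}, the measures $e^{-\alpha}d\nu_T$ have bounded total variation. Polynomials in $e^{-\alpha}$ are uniformly dense in the space of continuous functions on $[0,\infty]$. Hence \eqref{eq:laplace} implies that $\int\phi\,d\nu_T\to\int\phi\,d\nu$ for every continuous $\phi$ with compact support in $[0,\infty)$.

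We take $\phi(\alpha)=V(\alpha)e^{(iB-2\eta)\alpha}$. Since $d_a$ is real,
$$\int\phi\,d\nu_T=\sum_n\frac{d_{a+ib}(n)\,\bar r_n}{n^{2\sigma}}.$$
If $n\leq T^\theta$, the cutoff in \eqref{eq:R} equals $1$ at every divisor of $n$, so $q_n=d_{a+ib}(n)$ by \eqref{eq:telescope}. Consequently,
$$\Big|M_T-\int\phi\,d\nu_T\Big|\leq2\sum_{T^\theta<n\leq T^{\theta+\varepsilon}}\frac{f(n)}n,$$
which is controlled by Lemma \ref{lem:majorant}. Finally, $\int\phi\,d\nu-J=\int_\theta^{\theta+\varepsilon}\phi\,d\nu$. This is at most $\varepsilon$ times a constant depending only on $A$ and $c$.
\end{proof}

\subsection{The weighted average of the ratio}\label{sec:mean}

For a function $F$ on the line $\Re s=\sigma$, we set
$$\langle F\rangle_U=\frac1{H\sqrt\pi}\int_{U-H\ell}^{U+H\ell}F(\sigma+it)\,e^{-(t-U)^2/H^2}\,dt.$$

\begin{proposition}\label{prop:mean}
If $U$ is admissible, then
$$\big\langle\Phi\,|R|^2\big\rangle_U=M_T+O(1/T),\qquad \big\langle|R|^2\big\rangle_U\ll1.$$
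\end{proposition}

\begin{proof}
Let $R^*(s)=\sum_n\bar r_nn^{-s}$. On the line $\Re s=\sigma$, we have $\overline{R(s)}=R^*(2\sigma-s)$. Thus
$$\big\langle\Phi\,|R|^2\big\rangle_U=\frac1{iH\sqrt\pi}\int\Phi(s)R(s)R^*(2\sigma-s)\,e^{(s-\sigma-iU)^2/H^2}\,ds,$$
where the integral is taken from $\sigma+i(U-H\ell)$ to $\sigma+i(U+H\ell)$.

Since $U$ is admissible, the integrand is holomorphic in the rectangle between this segment and the line $\Re s=2$. We move the segment to that line and then complete it to the whole line. By Lemma \ref{lem:size} and the trivial bounds on $R$ and $R^*$, the error is $O(T^Ce^{-\ell^2})$.

On $\Re s=2$, the series $\Phi(s)R(s)=\sum_mq_mm^{-s}$ converges absolutely. Evaluating the Gaussian integrals term by term, we obtain
$$\sum_{m,n}\frac{q_m\bar r_n}{(mn)^\sigma}\Big(\frac nm\Big)^{iU}\exp\Big(-\frac{H^2}4\log^2\frac mn\Big).$$
The terms with $m=n$ add up to $M_T$.

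In the other terms, $n\leq X:=T^{\theta+\varepsilon}$, and therefore $|\log(m/n)|\geq1/(2X)$. Splitting the exponent into two halves, we see that the exponential factor is
$$O\big(e^{-H^2/(32X^2)}\,(n/m)^4\big).$$
Now $H/X$ is a fixed positive power of $T$. Also $q_m\ll m$ and $r_n\ll n$, by the divisor bound. Hence these terms add up to $O(1/T)$.

The same computation with $\Phi$ replaced by $1$ gives $\langle|R|^2\rangle_U=\sum_n|r_n|^2n^{-2\sigma}+O(1/T)$. This is bounded, by Lemma \ref{lem:majorant} with $v=2\eta$.
\end{proof}

\begin{proposition}\label{prop:negative}
One can choose $\theta,\eta,A,\varepsilon,\kappa'$ and $\delta_0>0$, depending only on $c$ and $\kappa$, in such a way that for all large $T$ and all admissible $U$,
$$-\Im\Big(\omega_U\big\langle\Phi\,|R|^2\big\rangle_U\Big)\geq\delta_0.$$
\end{proposition}

\begin{proof}
Choose $\theta\in(0,\kappa)$ such that $c(1+\theta)>1$. Since $c<1$ and $\theta<1$, we also have $c(1+\theta)<2$ and $c\theta<1$. Hence
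$$\int_0^\theta\sin\big(\pi c(1+2\alpha)\big)\,d\alpha=\frac{\sin\big(\pi c(1+\theta)\big)\,\sin(\pi c\theta)}{\pi c}<0.$$
Next, choose $\eta>0$ so small that
$$S:=\int_0^\theta\sin\big(\pi c(1+2\alpha)\big)\,e^{-2\eta\alpha}\,d\alpha<0.$$
When $A\to\infty$ with the other parameters fixed, \eqref{eq:J} gives
$$J=\frac A2\int_0^\theta e^{(2\pi ic-2\eta)\alpha}\,d\alpha+O(1),\qquad\text{so that}\qquad\Im(e^{i\pi c}J)=\frac A2\,S+O(1).$$
We fix $A$ such that $\Im(e^{i\pi c}J)<0$, and we call this number $-3\delta_0$. Last, we choose $\varepsilon$ with $C_1\varepsilon<\delta_0$ and $\theta+\varepsilon<\kappa$, and any $\kappa'\in(\theta+\varepsilon,\kappa)$. Since $\omega_U\to e^{i\pi c}$ uniformly in $U$, the claim follows from Propositions \ref{prop:diagonal} and \ref{prop:mean}.
\end{proof}

The parameters are now fixed. Combining Proposition \ref{prop:negative} with \eqref{eq:sign}, we get, for every admissible $U$ and every $I\supset I_U$,
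\begin{equation}\label{eq:key}
\delta_0\leq\Big\langle|\Phi|\,|R|^2\,\big(\min(1,\pi E_I)+C\Delta\big)\Big\rangle_U,
\end{equation}
where $E_I$ is evaluated at $t=\Im s$.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $I=[T,T+T^\kappa]$, and suppose that $D(I)=0$. Then no two zeros share an ordinate in $I$. Since the set of zeros is invariant under $\rho\mapsto1-\bar\rho$, all the zeros with ordinate in $I$ are on the critical line.

Take $U=T+T^\kappa/2$. For large $T$ we have $I_U\subset I$, so $U$ is admissible. The function $E_I$ vanishes identically, and Lemma \ref{lem:size} gives $|\Phi|\leq\ell^C$ on the range of integration. By \eqref{eq:key} and Proposition \ref{prop:mean},
$$\delta_0\ll\ell^C\Delta=\ell^C\big(T^{\kappa'-1}+T^{-\kappa'}\big).$$
This is false for large $T$. Hence $D(I)\geq1$.
\end{proof}

\section{The moments of ratios and the proportion of small gaps}\label{sec:moments}

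In this section, the Riemann hypothesis is assumed. Given $c\in(1/2,1)$, we choose $\kappa<1$ with $c>1/(1+\kappa)$, and we keep the parameters of Proposition \ref{prop:negative}.

To extract many small gaps from \eqref{eq:key}, we have to show that the weight $|\Phi||R|^2$ is not concentrated on a small set. The numerator $\zeta(s+a+ib)$ in the definition of $R$ was introduced for this purpose: it cancels the contribution of the small primes, as the normalization of \cite{CNN17} does for characteristic polynomials.

\subsection{Moments of the truncated ratio}

We use the following result, which is the analogue for $\zeta$ of the moment bound for ratios in \cite{CNN17}.

\begin{thm}[Rodgers \cite{Rod17}]\label{thm:rodgers}
Assume the Riemann hypothesis. For fixed $m>0$ and fixed complex numbers $\alpha,\beta$ with $\Re\beta>0$, the quantity
$$\frac1T\int_T^{2T}\left|\frac{\zeta\big(\frac12+\frac{\alpha}{\log T}+it\big)}{\zeta\big(\frac12+\frac{\beta}{\log T}+it\big)}\right|^m dt$$
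remains bounded as $T\to\infty$.
\end{thm}

For $m\geq1$, we write
$$\|F\|_m=\Big(\frac1T\int_{5T/4}^{7T/4}|F(\sigma+it)|^m\,dt\Big)^{1/m}.$$

\begin{proposition}\label{prop:moments}
For every fixed $m\geq1$, one has $\|\Phi\|_m\ll1$ and $\|R\|_m\ll1$.
\end{proposition}

\begin{proof}
The first bound is Theorem \ref{thm:rodgers} with $\alpha=\eta+iB$ and $\beta=\eta$.

For the second one, we write $R$ as an average of translates of $u(s)=\zeta(s+a)/\zeta(s)$. Let
$$g(x)=\frac1{2\pi}\int_\R V(\alpha)\,e^{i\alpha x}\,d\alpha.$$
Since $V$ is smooth and supported in $[-1,1]$, the function $g$ is entire, and for every $k$,
$$|g(x)|\ll_ke^{|\Im x|}\,(1+|\Re x|)^{-k}.$$
Fourier inversion gives $V(\alpha)=\int g(x)e^{-i\alpha x}\,dx$ along any horizontal line. Let $s=\sigma+it$ with $5T/4\leq t\leq7T/4$. On the line $\Im x=-\ell$, the point $s+ib+ix/\ell$ has real part $\sigma+1$. By absolute convergence,
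$$R(s)=\int_{\Im x=-\ell}g(x)\,u\Big(s+ib+\frac{ix}\ell\Big)\,dx.$$

We move the part $|\Re x|\leq\sqrt T$ of the contour to the real axis. By the Riemann hypothesis, no pole is crossed, and $|u|\leq T^C$ in the region swept, by Lemma \ref{lem:size}. If $k$ is taken large enough, the two vertical segments and the two remaining half-lines contribute $O(1/T)$. Hence
$$R(\sigma+it)=\int_{-\sqrt T}^{\sqrt T}g(x)\,u\Big(\sigma+i\Big(t+b+\frac x\ell\Big)\Big)\,dx+O(1/T).$$
All the heights $t+b+x/\ell$ lie in $[T,2T]$. By Minkowski's inequality,
$$\|R\|_m\leq\Big(\int_\R|g(x)|\,dx\Big)\Big(\frac1T\int_T^{2T}|u(\sigma+it)|^m\,dt\Big)^{1/m}+O(1/T).$$
We conclude by Theorem \ref{thm:rodgers} with $\alpha=\eta+A$ and $\beta=\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $I=[T,2T]$. For large $T$, every $U\in[4T/3,5T/3]$ is admissible and satisfies $I_U\subset[5T/4,7T/4]$. We average \eqref{eq:key} over these values of $U$. For each $t$, the Gaussian weight has integral at most $1$ with respect to $U$. Therefore
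$$\delta_0\leq\frac3T\int_{5T/4}^{7T/4}|\Phi(\sigma+it)|\,|R(\sigma+it)|^2\,\big(\min(1,\pi E_I(t))+C\Delta\big)\,dt.$$
We apply H\"older's inequality, the bound $\min(1,x)^2\leq x$ for $x\geq0$, and \eqref{eq:excess}. This gives
$$\delta_0\leq3\,\|\Phi\|_4\,\|R\|_8^2\,\bigg(\Big(\frac{\pi b\,D(I)}T\Big)^{1/2}+C\Delta\bigg).$$
The two norms are bounded by Proposition \ref{prop:moments}, and $\Delta\to0$. Hence, for large $T$,
$$D(I)\gg\frac Tb\gg T\log T,$$
which is the statement of the theorem. \qed

\section{The unitary model and the optimality of the constant}\label{sec:unitary}

On the circle, the half-plane property gives a deterministic inequality with no error term. We use the notation \eqref{eq:hk}.

\begin{proposition}\label{prop:circle}
Let $0<\varphi\leq2\pi/N$ with $N\geq2$, and suppose that the angular distances between $\lambda_1,\dots,\lambda_N$ are all at least $\varphi$. Then, for every $n\geq0$,
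$$\sum_{k=0}^n|h_k|^2\,\sin\frac{(N+2k)\varphi}2\geq0.$$
\end{proposition}

\begin{proof}
Let $F(z)=Z(e^{i\varphi}z)/Z(z)$. With principal arguments, the function
$$\arg(1-\bar\lambda_je^{i\varphi}z)-\arg(1-\bar\lambda_jz)$$
is bounded and harmonic in the unit disc. Its boundary value is $\varphi/2-\pi$ on the open arc from $e^{-i\varphi}\lambda_j$ to $\lambda_j$, and $\varphi/2$ outside the closure of this arc. These $N$ open arcs are disjoint. Summing over $j$, we find that $F$ has an argument in $[N\varphi/2-\pi,N\varphi/2]$ throughout the disc. Thus $\Im(e^{-iN\varphi/2}F)\leq0$.

Let $G(z)=\sum_{k\leq n}h_ke^{ik\varphi}z^k$, which is the truncation of $1/Z(e^{i\varphi}z)$. Then
$$F(z)G(z)=\sum_{k\leq n}h_kz^k+O(z^{n+1}).$$
Hence, for $r<1$, the mean of $F|G|^2$ on the circle $|z|=r$ is $\sum_{k\leq n}|h_k|^2e^{-ik\varphi}r^{2k}$. We multiply by $e^{-iN\varphi/2}$, take the imaginary part, and let $r\to1$.
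\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unitary}]
It is enough to consider $\varphi$ slightly larger than $2\pi/(N+n)$. We can then assume
$$\varphi\leq\frac{2\pi}N,\qquad \pi<\frac{(N+n)\varphi}2<2\pi,\qquad \frac{(n+1)\varphi}2<\pi.$$
Suppose that almost surely, all the angular distances are at least $\varphi$. Taking expectations in Proposition \ref{prop:circle} gives
$$0\leq\sum_{k=0}^n\sin\frac{(N+2k)\varphi}2=\frac{\sin\big((N+n)\varphi/2\big)\,\sin\big((n+1)\varphi/2\big)}{\sin(\varphi/2)}.$$
The right-hand side is negative, which is a contradiction.

For optimality, we use the discrete ensemble behind the constructions of \cite{Tao19,LR20}. Let $M=N+n$. For an $n$-element set $\mathcal S$ of $M$-th roots of unity, let $W(\mathcal S)$ be its Vandermonde determinant and $e_k(\mathcal S)$ its $k$-th elementary symmetric function. For $0\leq k\leq n$, the product $e_k(\mathcal S)W(\mathcal S)$ is, up to sign, the determinant of $(\lambda^j)$, where $\lambda\in\mathcal S$ and $j\in\{0,\dots,n\}\setminus\{n-k\}$. These exponents are distinct modulo $M$. By the Cauchy--Binet formula,
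$$\sum_{\mathcal S}|e_k(\mathcal S)|^2\,|W(\mathcal S)|^2=M^n.$$
The case $k=0$ shows that $M^{-n}|W(\mathcal S)|^2$ is a probability distribution. Under it, $\E|e_k(\mathcal S)|^2=1$ for $0\leq k\leq n$.

Let $\lambda_1,\dots,\lambda_N$ be the $M$-th roots of unity which are not in $\mathcal S$. Then
$$Z(z)\prod_{\lambda\in\mathcal S}(1-\bar\lambda z)=1-z^M,$$
so that $|h_k|=|e_k(\mathcal S)|$ for $k\leq n$. These points satisfy the moment assumption of the theorem, and their angular distances are always at least $2\pi/(N+n)$.
\end{proof}

\begin{rmk}
The ratio $n/N$ plays the role of the exponent $\theta$ in Section \ref{sec:local}. In units of the mean spacing, the optimal constant of Theorem \ref{thm:unitary} is $1/(1+n/N)$, which matches the threshold $1/(1+\theta)$ of Proposition \ref{prop:negative}. To go below $1/2$ by the present method, one would need the mean value of Proposition \ref{prop:mean} for Dirichlet polynomials longer than $T$.
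\end{rmk}

\end{document}
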